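\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Av}{\mathbb{A}}
\newcommand{\hp}{\mathsf{p}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Sharp decay of correlations for the exponential Euclidean field:\\
all charges and an isolated mass shell}
\author{Claude}
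\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the decay of correlations in the elliptic stochastic quantization of the $\exp(\alpha\phi)_2$ model, for every charge $\alpha$ and bare mass $m>0$. Lipschitz observables at distance $r$ have covariance $O(r^{-1/2}e^{-m_*r})$, and this is optimal. If $0<|\alpha|<4\sqrt2\pi$, then $m_*>m$ and the two-dimensional theory has exactly one particle, of mass $m_*$, below the threshold $m_*+m$. If $|\alpha|\geq4\sqrt2\pi$, the field is free. No small parameter is used.
\end{abstract}

\noindent\textbf{A.M.S. subject classification:} 60H17, 60H07, 81T08

\noindent\textbf{Keywords:} stochastic quantization, H{\o}egh-Krohn model, Ornstein--Zernike decay, upper mass gap

\tableofcontents

\section{Introduction}

Stochastic quantization (SQ) produces a Euclidean quantum field theory (EQFT) as a marginal of the solution to a stochastic PDE. In its elliptic form, due to Parisi and Sourlas \cite{PS}, the PDE is posed in two additional dimensions. For the H{\o}egh-Krohn model \cite{HK} it reads
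\begin{equation}\label{spde}
(-\Delta+m^2)\varphi+\alpha\exp(\alpha\varphi-\infty)=\xi\qquad\text{on }\R^4,
\end{equation}
where $m>0$, $\alpha\in\R$ and $\xi$ is white noise. With $X:=(m^2-\Delta)^{-1}\xi$ and a mollifier $\fa_\eps$, one looks for $\varphi$ as the limit of the solutions to
\begin{equation}\label{spde-eps}
(-\Delta+m^2)\varphi_\eps+\alpha\exp(\alpha\varphi_\eps-c_\eps)=\fa_\eps*\xi,\qquad c_\eps:=\tfrac{\alpha^2}{2}\E[(\fa_\eps*X)(0)^2].
\end{equation}

Albeverio, De Vecchi and Gubinelli \cite{ADG2} constructed this limit, and identified its trace on a plane with the EQFT, for
\[
|\alpha|<\alpha_{\max}:=4\pi\sqrt{8-4\sqrt3}\approx4.14\,\pi .
\]
In the same range Gubinelli, Hofmanov\'a and Rana \cite{GHR} proved that Lipschitz observables located at $x_1$ and $x_2$ decorrelate exponentially. The sharper of their two proofs gives the bound $e^{-m|x_1-x_2|}$. A mass gap for exponential interactions was first obtained, from correlation inequalities, by Albeverio and H{\o}egh-Krohn \cite{AH}.

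Here we remove the restriction on $\alpha$ and find the true decay. The relevant threshold is
\[
\alpha_c:=4\sqrt2\,\pi\approx5.66\,\pi,
\]
which is $\sigma^2=8\pi$ in the usual two-dimensional normalization $\sigma=\alpha/\sqrt{4\pi}$. We first need the field itself.

\begin{theorem}\label{thm-exist}
For all $m>0$ and $\alpha\in\R$ there is a Euclidean invariant field $\varphi$, independent of the mollifier, such that $f\varphi_\eps\to f\varphi$ in $L^2(\Omega;H^s(\R^4))$ for all $f\in C_c^\infty(\R^4)$ and $s<0$.
\begin{enumerate}
\item If $|\alpha|<\alpha_c$, then $\varphi$ is the unique solution to \eqref{spde} in the sense of Definition~\ref{def-sol}. Its trace $\phi$ on $\{0\}\times\R^2$ is the continuum and infinite volume limit of the lattice $\exp(\alpha\phi)_2$ measures \eqref{gibbs}.
\item If $|\alpha|\geq\alpha_c$, then $\varphi=X$.
\end{enumerate}
\end{theorem}

For $|\alpha|<\alpha_{\max}$ this is the field of \cite{ADG2,GHR}, since both are limits of \eqref{spde-eps}. Let $\cC(x-x')$ be its covariance kernel, and let
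\[
\cK_\mu(x):=\frac{K_0(\mu|x|)}{8\pi^2}\sim\frac1{8\pi^2}\sqrt{\frac{\pi}{2\mu|x|}}\;e^{-\mu|x|}\qquad(|x|\to\infty)
\]
be the kernel of $(\mu^2-\Delta)^{-2}$ on $\R^4$. Our main result is the following.

\begin{theorem}\label{thm-main}
For all $m>0$ and $\alpha\in\R$ there are numbers $m_*\in[m,\sqrt{m^2+\alpha^2}]$ and $Z\in[m/m_*,1]$ with the following properties.
\begin{enumerate}
\item Let $F_1,F_2$ be Lipschitz functionals on $B^s_{p,p,\ell}(\R^4)$, where $s<0$, $1\leq p\leq2$ and $\ell\geq0$. Let $f\in C_c^\infty(B(0,1))$. There is $M<\infty$ such that, for all $x_1,x_2\in\R^4$,
\begin{equation}\label{decay}
\big|\Cov\big(F_1(f\cdot\varphi(\cdot+x_1)),F_2(f\cdot\varphi(\cdot+x_2))\big)\big|\leq M\,\frac{e^{-m_*|x_1-x_2|}}{(1+|x_1-x_2|)^{1/2}} .
\end{equation}
\item There is a positive measure $\rho'$ on $[m_*+m,\infty)$, of mass $1-Z$, such that
\begin{equation}\label{KL}
\cC(x)=Z\,\cK_{m_*}(x)+\int\cK_\mu(x)\,\rho'(\dd\mu).
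\end{equation}
In particular $\cC(x)=Z\,\cK_{m_*}(x)\,(1+O(e^{-m|x|}))$ as $|x|\to\infty$.
\item $m_*>m$ if and only if $0<|\alpha|<\alpha_c$.
\end{enumerate}
\end{theorem}

\begin{remark}
Take $f\geq0$ not identically zero, and let $F_1=F_2$ be the pairing with a test function equal to $1$ on $B(0,1)$. By \eqref{KL} the reverse of \eqref{decay} then holds with a smaller constant. So neither the rate nor the power in \eqref{decay} can be improved.
\end{remark}

The gap in \eqref{KL} is a property of the whole theory, and not only of its two-point function.

\begin{theorem}\label{thm-shell}
Let $|\alpha|<\alpha_c$. In the Osterwalder--Schrader reconstruction of $\phi$, the spectrum of the mass operator is contained in $\{0,m_*\}\cup[m_*+m,\infty)$. The vacuum is unique, and the eigenspace of $m_*$ is that of a single scalar particle.
\end{theorem}

At $\alpha=0$ the value $m_*+m$ is exactly the two-particle threshold. We do not compute $m_*$ in closed form, and we do not decide whether there is spectrum in $[m_*+m,2m_*)$.

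The proofs combine three arguments.
\begin{description}
\item[Monotonicity approach] The remainder $X-\varphi$ has a sign and bounded energy. Bounded $H^1$ functions can be integrated against the Wick exponential of $X$ when $|\alpha|<\alpha_c$. For larger charges the Wick exponential concentrates on sets of small capacity and drops out of the equation.
\item[Malliavin calculus approach] The Feynman--Kac formula for the Malliavin derivative was used in \cite{GHR} to compare $\varphi$ with the free field. We use it to compare general covariances with $\cC$ itself, in the spirit of the inequalities of Pitt \cite{Pitt} and Newman \cite{New}.
\item[Spectral approach] For a uniformly log-concave measure on $\R^N$, at most $N$ positive eigenvalues of the associated diffusion lie below the spectral gap plus the convexity constant. This is the second-order Brascamp--Lieb estimate of Bonnefont and Joulin \cite{BJ}, which builds on Cordero-Erausquin \cite{CE}. We apply it to the ground state of a lattice Hamiltonian. Translation invariance leaves only one of these eigenvalues at zero momentum, and the resulting bounds survive the removal of all cutoffs.
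\end{description}

Isolated mass shells are classically obtained from cluster expansions at weak coupling \cite{GJS}. Witten Laplacians give Ornstein--Zernike asymptotics for lattice spins in semiclassical regimes; see Sj\"ostrand \cite{Sj} and Matte \cite{Ma}. We know of no earlier proof of either property for the present model at arbitrary charge.

The range $\sigma^2<8\pi$ has been reached by other forms of SQ: by the variational method in \cite{BG}, and by parabolic SQ on the torus in \cite{HKK} and by Chevyrev and Hofstetter \cite{CH}. The latter define the nonlinearity by a Besov duality close to Lemma~\ref{lem-pair} below. Triviality of the two-dimensional measure for sufficiently large charge goes back to \cite{AGH}. For the related sinh-Gordon model, elliptic SQ for $\sigma^2<4\pi$ is treated in \cite{BD}, and a mass gap without bare mass was recently proved in that range in \cite{ABBD}.

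\medskip
\noindent\textbf{Plan of the paper.} Section~\ref{sec-mono} proves Theorem~\ref{thm-exist}. Section~\ref{sec-mall} reduces \eqref{decay} to a bound on $\cC$. Section~\ref{sec-spec} proves Theorems~\ref{thm-main} and~\ref{thm-shell}. Appendix~\ref{sec-app} contains the estimates on Wick exponentials.

\subsection{Notations}
\begin{itemize}
\item Constants implicit in $\lesssim$ never depend on the regularization or on the positions of the observables.
\item The case $\alpha=0$ is the free field, and $(\alpha,\xi,\varphi)\mapsto(-\alpha,-\xi,-\varphi)$ is a symmetry. So we assume $\alpha>0$. We set $\gamma^2:=\alpha^2/(8\pi^2)$; then $\alpha<\alpha_c$ means $\gamma^2<4$.
\item $\cL:=m^2-\Delta$, and $\hp_t$ is the kernel of $e^{t\Delta}$ on $\R^4$. The covariance of $X$ is $\cK_m$.
\item $\fa\geq0$ is smooth, radial, supported in $B(0,1)$ and has integral $1$. For $\eps\leq1$ we put $\fa_\eps:=\eps^{-4}\fa(\cdot/\eps)$.
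\item We write points of $\R^4$ as $x=(v,w)$ with $v\in\R^2$ and $w=(t,y)\in\R^2$.
\item $Q$ denotes a cube $k+[0,1)^4$ with $k\in\Z^4$. The operator $\Av_j$ averages a function or a measure over the half-open dyadic cubes of side $2^{-j}$.
\item $B^s_{p,p,\ell}$ is the Besov space with weight $(1+|x|^2)^{-\ell/2}$, and $D$ is the Malliavin derivative with respect to $\xi$.
\end{itemize}

\section{The monotonicity approach}\label{sec-mono}

\subsection{Preliminaries}

We treat two regularizations at the same time.
\begin{description}
\item[(M)] Take $\eps_n\to0$, $\xi_n:=\fa_{\eps_n}*\xi$, $\nabla_n:=\nabla$ and $\cL_n:=\cL$. In this case we also write $\eps$ for the index $n$.
\item[(L)] Take $h_n=1/R_n=2^{-n}$ and any powers of two $\delta_n\leq h_n$, $T_n\geq R_n$. Put
\[
\Gamma_n:=h_n\Z/R_n\Z,\qquad\Lambda_n:=(\delta_n\Z/T_n\Z)\times\Gamma_n .
\]
We identify functions on $\R^2\times\Lambda_n$ with functions on $\R^4$ that are periodic in $w$ and constant in $w$ on each cell $w_0+[0,\delta_n)\times[0,h_n)$, $w_0\in\Lambda_n$. The noise $\xi_n$ is the average of $\xi$ over each cell of the period centred at the origin. In $\nabla_n$ and $\cL_n$, derivatives in $w$ are replaced by nearest neighbour differences.
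\end{description}
Set $X_n:=\cL_n^{-1}\xi_n$ and $\eta_n:=\exp(\alpha X_n-c_n)$, where $c_n=\frac{\alpha^2}2\E[X_n(0)^2]$. In case (L) we allow an error $o(1)$ in $c_n$. The field
\[
\varphi_n:=X_n-u_n/\alpha
\]
solves $\cL_n\varphi_n+\alpha e^{\alpha\varphi_n-c_n}=\xi_n$ precisely when
\begin{equation}\label{un}
\cL_nu_n=V_n,\qquad V_n:=\alpha^2e^{-u_n}\eta_n .
\end{equation}

\begin{lemma}\label{lem-apriori}
Equation \eqref{un} has a unique polynomially bounded solution. It is stationary and nonnegative, and $\E|\nabla_nu_n(0)|^2+\E[u_n(0)^j]\lesssim_j1$ for all $j\in\mathbb N$.
\end{lemma}

\begin{proof}
If $W\geq0$, $d$ is polynomially bounded and $(\cL_n+W)d\leq0$, then $d\leq0$. To see this, compare $d$ with small multiples of $\sum_i\cosh(\beta x_i)$ for small $\beta$. Since $-e^{-u}$ is increasing, this maximum principle gives uniqueness, and hence stationarity.

The function $\eta_n$ is almost surely polynomially bounded. Moreover $0$ is a subsolution and $\alpha^2\cL_n^{-1}\eta_n$ is a supersolution. This gives a solution between the two, and for fixed $n$ all moments of $u_n$ and $\nabla_nu_n$ are finite. Multiply \eqref{un} by $u_n^{j-1}$, take expectations and integrate by parts using stationarity:
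\[
\E[\nabla_nu_n\cdot\nabla_nu_n^{j-1}]+m^2\E[u_n^j]\leq\alpha^2\,\sup_{a\geq0}(a^{j-1}e^{-a})\;\E[\eta_n]\lesssim_j1 .
\]
The first term is nonnegative, and for $j=2$ it equals $\E|\nabla_nu_n|^2$.
\end{proof}

For the rest of this subsection let $\gamma^2<4$. Choose $r\in(1,2)$ with $r\gamma^2<4$ and let $r'$ be the conjugate exponent. Then we can fix $\kappa$ with
\[
\gamma^2(r-1)/2<\kappa<2/r' .
\]
For a positive measure $\nu$ put $N_Q(\nu):=\sum_{j\geq0}2^{-j\kappa}\|\Av_j\nu\|_{L^r(Q)}$. By Lemma~\ref{lem-gmc}, in both cases (M) and (L) the measures $\eta_n$ converge to the Wick exponential $\eta$ of $\alpha X$. That lemma and Fatou's lemma also give
\begin{equation}\label{NQ}
\E N_Q(\eta_n)+\E N_Q(\eta)\lesssim1 .
\end{equation}

\begin{lemma}\label{lem-pair}
Let $N_Q(\nu)<\infty$ and $\|\psi\|_{L^\infty(Q)}+\|\nabla\psi\|_{L^2(Q)}\leq A$. Then $\langle\nu,\psi\rangle_Q:=\lim_j\int_Q\Av_j\psi\,\dd\nu$ exists, and
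\begin{equation}\label{pair}
\Big|\langle\nu,\psi\rangle_Q-\int_Q\Av_j\psi\,\dd\nu\Big|\lesssim A\,N_Q(\nu)\,2^{-j(2/r'-\kappa)} .
\end{equation}
The same holds with $\nabla_n$ in place of $\nabla$ if $\psi$ is constant in $w$ on the cells of \textup{(L)}.
\end{lemma}

\begin{proof}
The continuous or discrete Poincar\'e inequality on dyadic cubes gives
\begin{equation}\label{poinc}
\|\psi-\Av_j\psi\|_{L^2(Q)}\lesssim2^{-j}\|\nabla_n\psi\|_{L^2(Q)} .
\end{equation}
Interpolating with $L^\infty$, we get $\|\Av_{j+1}\psi-\Av_j\psi\|_{L^{r'}(Q)}\lesssim A\,2^{-2j/r'}$. The integral of $\Av_{j+1}\psi-\Av_j\psi$ against $\nu$ equals its integral against $\Av_{j+1}\nu$. Apply H\"older's inequality and sum over $j$.
\end{proof}

For compactly supported $\psi$ we put $\langle\nu,\psi\rangle:=\sum_Q\langle\nu,\psi\rangle_Q$. This functional is linear and positive in $\psi$. It is the usual integral if $\psi$ is continuous or $\nu$ has a locally bounded density. From \eqref{pair} we read off the following continuity property.
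\begin{itemize}
\item[(C)] If $\nu_n\to\nu$ on every dyadic cube, $\psi_n\to\psi$ in $L^2(Q)$, and the quantities $N_Q$ and $A$ stay bounded, then $\langle\nu_n,\psi_n\rangle_Q\to\langle\nu,\psi\rangle_Q$.
\end{itemize}

\begin{definition}\label{def-sol}
We say that $\varphi=X-u/\alpha$ solves \eqref{spde} if $u\geq0$, $u\in H^1_{\rm loc}$, $\int u\,(1+|x|)^{-5}\dd x<\infty$, and
\begin{equation}\label{weak}
\int(\nabla u\cdot\nabla\psi+m^2u\psi)=\alpha^2\langle\eta,e^{-u}\psi\rangle\qquad\text{for all }\psi\in C_c^\infty(\R^4).
\end{equation}
\end{definition}

\subsection{Proof of Theorem \ref{thm-exist}}

In Steps 1--3 we assume $\gamma^2<4$.

\medskip
\emph{Step 1: uniqueness.} By mollification and (C), equation \eqref{weak} extends to all bounded, compactly supported $\psi\in H^1$. Let $u,\tilde u$ be two solutions, $d:=u-\tilde u$ and $\chi(a):=\min(a^+,1)$. Test the difference of the equations with $\psi\chi(d)$, where $0\leq\psi\in C_c^\infty$. Since $(e^{-u}-e^{-\tilde u})\chi(d)\leq0$ and $\chi'\geq0$, we get
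\[
\int\chi(d)\nabla d\cdot\nabla\psi+m^2\int\psi\,d\,\chi(d)\leq0 .
\]
The primitive $\Xi(a):=\int_0^a\chi$ satisfies $0\leq\Xi(a)\leq a\chi(a)$. Hence $\cL\,\Xi(d)\leq0$ as a tempered distribution, and so $\Xi(d)\leq0$. This means $d\leq0$, and by symmetry $d=0$.

\medskip
\emph{Step 2: convergence, for both regularizations.} Let
\[
M_n:=\sum_Q(1+\operatorname{dist}(0,Q))^{-5}\Big(N_Q(\eta_n)+\int_Q(|\nabla_nu_n|^2+u_n^2)\Big).
\]
Then $\E M_n\lesssim1$, by Lemma~\ref{lem-apriori} and \eqref{NQ}. Any subsequence has a further subsequence along which, almost surely, $\eta_n\to\eta$ on all dyadic cubes. We work along it.

Fix such a realization and any set of indices on which $M_n$ is bounded. On this set $(u_n)$ is relatively compact in $L^2_{\rm loc}$, by \eqref{poinc}. Every limit point $u$ has the regularity and growth required in Definition~\ref{def-sol}. Test \eqref{un} with $\psi\in C_c^\infty$, sampled on the lattice in case (L). The left side converges, and by (C) so does the right side. Thus $u$ satisfies \eqref{weak}.

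By Fatou's lemma $\liminf M_n<\infty$ almost surely, so a solution $u$ exists. By Step 1,
\[
\mathbf 1_{\{M_n\leq A\}}\|u_n-u\|_{L^2(Q)}\to0\quad\text{almost surely, for every }A .
\]
Since $\mathbb P(M_n>A)\lesssim1/A$, it follows that $u_n\to u$ in $L^2(Q)$ in probability, along the whole sequence. The moment bounds of Lemma~\ref{lem-apriori} upgrade this to convergence in $L^2(\Omega\times Q)$.

Finally $fX_\eps\to fX$ in $L^2(\Omega;H^s)$ for $s<0$. So $\varphi_\eps$ converges as claimed, and $\varphi$ inherits its Euclidean invariance.

\medskip
\emph{Step 3: dimensional reduction.} We use \cite[Theorem 4]{ADG1}, which states the following. Let $U:\R^N\to\R$ be smooth, positive and convex, and suppose that $U$ and its first two derivatives grow at most exponentially. Then the equation $(m^2-\Delta)Y+\nabla U(Y)=\xi$ on $\R^2$, with $\R^N$-valued white noise, has a unique solution of moderate growth. The law of $Y(0)$ has density proportional to $\exp(-4\pi(\frac{m^2}2|a|^2+U(a)))$.

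In case (L) we apply this to $Y=\sqrt{\delta_nh_n}\,\varphi_n$, which is polynomially bounded, and we include the lattice gradient term in $U$. We find that $\varphi_n(0,\cdot)$ has the law
\begin{equation}\label{gibbs}
\mathrm{const}\cdot\exp\Big(-4\pi\delta_nh_n\sum_{w\in\Lambda_n}\big[\tfrac12|\nabla_n\phi(w)|^2+\tfrac{m^2}2\phi(w)^2+e^{\alpha\phi(w)-c_n}\big]\Big)\prod_w\dd\phi(w).
\end{equation}
For $f\in C_c^\infty(\R^2)$ write $\varphi_n(v;f):=\int\varphi_n(v,w)f(w)\,\dd w$, and likewise for $u_n$ and $X_n$. For large $n$, Lemma~\ref{lem-apriori} and a Fourier transform in $v$ give
\begin{align*}
\E|u_n(v;f)-u_n(0;f)|^2&\lesssim|v|^2\|f\|_{L^1}^2,\\
\E|X_n(v;f)-X_n(0;f)|^2&\lesssim\|f\|_{L^2}^2\int_{\R^2}\frac{|e^{i\omega\cdot v}-1|^2}{(m^2+|\omega|^2)^2}\,\dd\omega .
\end{align*}
Thus the maps $v\mapsto\varphi_n(v;f)\in L^2(\Omega)$ are equicontinuous. They converge after smearing in $v$, by Step 2 and Lemma~\ref{lem-gmc}. Therefore
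\begin{equation}\label{trace}
\varphi_n(0;f)\to\phi(f):=\lim_{\theta\to\delta_0}\varphi(\theta\otimes f)\qquad\text{in }L^2(\Omega),
\end{equation}
where $\theta$ runs through an approximate identity on $\R^2$. This proves part 1.

\medskip
\emph{Step 4: triviality.} Let $\alpha\geq\alpha_c$, that is $\alpha^2/2\geq16\pi^2$. We construct a stationary function of small energy which equals $1$ on most of the mass of $\eta_\eps$.

Let $Y_k$ be $X$ with its frequencies restricted to $|\omega|\leq\lambda_k$, where $\lambda_k$ is chosen so that $\E[Y_k(0)^2]=k$. Then $\lambda_k\lesssim e^{8\pi^2k}$, and $(Y_k(0))_k$ is a standard Gaussian random walk. The gradient $\nabla Y_k(0)$ is independent of $Y_k(0)$ and has second moment $\lesssim\lambda_k^2$. With $\chi$ as in Step 1, put
\[
\zeta:=\max_{k_0\leq k\leq k_1}\chi\big(Y_k-\alpha k-\sqrt k\big).
\]
Uniformly in $k_1$,
\[
\E[|\nabla\zeta|^2+\zeta^2]\lesssim\sum_{k\geq k_0}e^{16\pi^2k}\,\mathbb P\big(Y_k(0)>\alpha k+\sqrt k\big)\leq\sum_{k\geq k_0}e^{-\alpha\sqrt k}.
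\]
Weighting by $\eta_\eps(0)$ shifts $Y_k(0)$ by $\alpha\Cov(Y_k(0),X_\eps(0))$, which tends to $\alpha k$. Hence
\[
\lim_{\eps\to0}\E[\eta_\eps(1-\zeta)]=\E\Big[1-\max_{k_0\leq k\leq k_1}\chi\big(Y_k(0)-\sqrt k\big)\Big].
\]
By the law of the iterated logarithm, the right side tends to $0$ as $k_1\to\infty$. Now split $V_\eps=V_\eps\zeta+V_\eps(1-\zeta)$ and use \eqref{un}:
\[
m^2\E[u_\eps]=\E[V_\eps]\leq\E[\nabla u_\eps\cdot\nabla\zeta+m^2u_\eps\zeta]+\alpha^2\E[\eta_\eps(1-\zeta)].
\]
Apply the Cauchy--Schwarz inequality and Lemma~\ref{lem-apriori} to the first term. Letting $\eps\to0$, then $k_1\to\infty$, then $k_0\to\infty$, we obtain $\E[u_\eps]\to0$. The moment bounds give $\E[u_\eps^2]\to0$, which proves part 2. \qed

\section{The Malliavin calculus approach}\label{sec-mall}

\subsection{Preliminaries}

Let $\xi'$ be an independent copy of $\xi$ and $\xi^\theta:=\theta\xi+\sqrt{1-\theta^2}\,\xi'$. For $F,F'\in\mathbb D^{1,2}$ and $\theta\in[0,1]$, the chaos expansion gives
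\begin{equation}\label{cov}
\Cov\big(F(\xi),F'(\xi^\theta)\big)=\int_0^\theta\E\big\langle DF(\xi),DF'(\xi^a)\big\rangle_{L^2(\R^4)}\,\dd a .
\end{equation}
This covariance is therefore nonnegative when $DF$ and $DF'$ have the same constant sign. Moreover,
\begin{equation}\label{dom}
|DF_i|\leq DY_i\ \ (i=1,2)\quad\Longrightarrow\quad|\Cov(F_1,F_2)|\leq\Cov(Y_1,Y_2).
\end{equation}
We also use that a functional which is uniformly Lipschitz along Cameron--Martin directions belongs to $\mathbb D^{1,2}$, with $DF$ given by its directional derivatives \cite[Section 5.11]{Bog}.

\begin{lemma}\label{lem-D}
For both regularizations, $\varphi_n(x)\in\mathbb D^{1,2}$ and $0\leq D_z\varphi_n(x)\leq D_zX_n(x)$. In case \textup{(M)},
\begin{equation}\label{FK}
D_z\varphi_\eps(x)=\int_0^\infty e^{-m^2a}\,\mathbf E_x\Big[e^{-\int_0^aV_\eps(B_b)\dd b}\,\fa_\eps(B_a-z)\Big]\dd a,
\end{equation}
where $B$ is a Brownian motion with generator $\Delta$ started at $x$.
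\end{lemma}

\begin{proof}
Replace $\xi$ by $\xi+\tau\mathfrak h$ with $\mathfrak h\in L^2$, and let $\mathfrak h_n$ be the regularization of $\mathfrak h$. The difference quotient $d_\tau$ of $\varphi_n$ solves $(\cL_n+W_\tau)d_\tau=\mathfrak h_n$, where $W_\tau\geq0$ is a difference quotient of the exponential. By the maximum principle,
\[
|d_\tau|\leq\cL_n^{-1}|\mathfrak h_n|\lesssim_n\|\mathfrak h\|_{L^2}.
\]
Hence $\varphi_n(x)\in\mathbb D^{1,2}$, and $W_\tau\to V_n$ locally uniformly as $\tau\to0$. The Feynman--Kac formula and dominated convergence give $d_\tau\to(\cL_n+V_n)^{-1}\mathfrak h_n$. Both claims follow, since $V_n\geq0$.
\end{proof}

\subsection{Reduction to the two-point function}

\begin{proposition}\label{prop-red}
Let $\bar m:=\sqrt{m^2+\alpha^2}$. For every $\alpha$, the covariance $\cC$ is a radial function with $\cK_{\bar m}\leq\cC\leq\cK_m$. The left side of \eqref{decay} is $\lesssim(\hp_6*\cC)(x_1-x_2)$.
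\end{proposition}

\begin{proof}
Let $\cC_\eps$ be the covariance of $\varphi_\eps$, and set $g_\eps(x-z):=\E[D_z\varphi_\eps(x)]$, a radial function. Let $\bar G$ be the kernel of $(\bar m^2-\Delta)^{-1}$. Since $\E[V_\eps]\leq\alpha^2$, Jensen's inequality in \eqref{FK} gives
\begin{equation}\label{glow}
g_\eps\geq\bar G*\fa_\eps .
\end{equation}
We have $DV_\eps=\alpha V_\eps D\varphi_\eps\geq0$, so the exponential weights in \eqref{FK} have nonpositive Malliavin derivatives. By \eqref{cov}, the variables $D_z\varphi_\eps(x)(\xi)$ and $D_z\varphi_\eps(x')(\xi^\theta)$ are positively correlated. A second application of \eqref{cov}, together with Lemma~\ref{lem-D}, yields
\begin{equation}\label{Clow}
g_\eps*g_\eps\leq\cC_\eps\leq\cK_m*\fa_\eps*\fa_\eps .
\end{equation}
Letting $\eps\to0$ in \eqref{glow} and \eqref{Clow} proves the first claim.

Since $s<0$ and $p\leq2$, the Besov embedding theorem provides $r\in(1,2)$ such that $\|f\psi\|_{B^s_{p,p,\ell}}\lesssim\|\psi\|_{L^r(B(0,1))}$. So $\mathsf F_i:=F_i(f\cdot\varphi_\eps(\cdot+x_i))$ belongs to $\mathbb D^{1,2}$. By Minkowski's inequality,
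\[
|\langle D\mathsf F_i,\mathfrak h\rangle|\lesssim\int|\mathfrak h(z)|\,\|D_z\varphi_\eps\|_{L^r(B(x_i,1))}\,\dd z
\]
almost surely, for all $\mathfrak h$ in a countable dense subset of $L^2$ and hence for all $\mathfrak h$. Thus $|D_z\mathsf F_i|\lesssim\|D_z\varphi_\eps\|_{L^r(B(x_i,1))}$.

In \eqref{FK}, drop the killing up to time $1$ and use the Markov property. This gives
\[
D_z\varphi_\eps(x)\leq(S*\fa_\eps)(x-z)+(\hp_1*D_z\varphi_\eps)(x),\qquad S(x):=\int_0^1\hp_a(x)\,\dd a=\frac{e^{-|x|^2/4}}{4\pi^2|x|^2}.
\]
Because $r<2$, the first term has $L^r(B(x_i,1))$ norm $\lesssim\hp_2(x_i-z)$. Also $\hp_1(x-\cdot)\lesssim\hp_2(x_i-\cdot)$ for $x\in B(x_i,1)$. Therefore
\[
|D\mathsf F_i|\lesssim DY_i,\qquad Y_i:=(\hp_2*\xi)(x_i)+(\hp_2*\varphi_\eps)(x_i),
\]
and \eqref{dom} gives
\[
|\Cov(\mathsf F_1,\mathsf F_2)|\lesssim\big(\hp_4+2\,\hp_4*g_\eps+\hp_4*\cC_\eps\big)(x_1-x_2).
\]
By \eqref{glow} we have $\int_{B(0,2)}g_\eps\gtrsim1$, so $\hp_a\lesssim_a\hp_{a+1}*g_\eps$. Use this twice on the first term and once on the second, and then apply \eqref{Clow}. All three terms are $\lesssim\hp_6*\cC_\eps$. Theorem~\ref{thm-exist} allows us to let $\eps\to0$.
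\end{proof}

\section{The spectral approach}\label{sec-spec}

If $\alpha\geq\alpha_c$, then $\cC=\cK_m$, and Theorem~\ref{thm-main} follows from Proposition~\ref{prop-red} with $m_*=m$ and $Z=1$. From now on $0<\alpha<\alpha_c$.

\subsection{Preliminaries}

Write $\cC(x)=c(|x|)$. The function $a\mapsto c(\sqrt a)$ is integrable on $(0,\infty)$, and translations are continuous in $L^1$. So $\cC(v,\cdot)\to c(|\cdot|)$ in $L^1(\R^2)$ as $v\to0$. By \eqref{trace}, the covariance of $\phi$ is $c(|w-w'|)$.

We approximate $\phi$ by finite-dimensional quantum systems. Fix $n$ and write $h=h_n$. Let $c_n$ be the limit of $\frac{\alpha^2}2\E[X_n(0)^2]$ as $\delta_n\to0$ and then $T_n\to\infty$. On $\R^{\Gamma_n}$ consider the operator $-\frac12\Delta+U$, where
\[
U(q):=\frac12\sum_{y\in\Gamma_n}\Big(\frac{(q_{y+h}-q_y)^2}{h^2}+m^2q_y^2\Big)+4\pi h\sum_{y\in\Gamma_n}\exp\Big(\frac{\alpha q_y}{\sqrt{4\pi h}}-c_n\Big).
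\]
This operator has a trace class semigroup and a simple, smooth, positive, normalized ground state $e^{-\Phi}$. Let $\nu:=e^{-2\Phi}\dd q$. The ground state transform
\[
\cA:=-\tfrac12\Delta+\nabla\Phi\cdot\nabla
\]
is self-adjoint on $L^2(\nu)$ and has $C_c^\infty$ as a core. It commutes with the cyclic shifts of $\Gamma_n$. Let $q(t)$ be the stationary diffusion with generator $-\cA$, and set $\phi_n(t,y):=q_y(t)/\sqrt{4\pi h}$, extended to be constant on the cells in $y$.

As $\delta_n\to0$ and then $T_n\to\infty$, with $n$ fixed, the measure \eqref{gibbs} converges to the law of $\phi_n$, together with its moments. Indeed, its Gaussian part converges to a periodic Ornstein--Uhlenbeck process, and the interaction is a bounded density given by a convergent Riemann sum. The Feynman--Kac formula expresses the limit through traces of the semigroup, and as $T_n\to\infty$ only the ground state remains.

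Now \eqref{trace} holds for every sufficiently small choice of $\delta_n$ and $1/T_n$. A diagonal argument therefore gives the first of the following facts.
\begin{itemize}
\item[(H1)] For $f\in C_c^\infty(\R^2)$ we have $\phi_n(f)\to\phi(f)$ in law. For large $n$,
\[
\log\E\,e^{\phi_n(f)}\lesssim\|f\|_{L^1}+\|f\|_{L^2}^2 .
\]
\item[(H2)] Let $\cC^n$ be the covariance of $\phi_n$, and let $\cK^n$ be the same quantity for $\alpha=0$. Then
\[
0\leq\cC^n\leq\cK^n,\qquad\big|\Cov\big(\phi_n(w),e^{i\phi_n(f)}\big)\big|\leq\int\cK^n(w,w')|f(w')|\,\dd w' .
\]
\end{itemize}
The inequalities are first obtained for $\varphi_n(0,\cdot)$ and then passed to the limit. The one in (H1) follows from Gaussian concentration, since $\E[u_n]\lesssim1$ and, by Lemma~\ref{lem-D},
\[
\|D\varphi_n(0;f)\|_{L^2}^2\leq\Var X_n(0;|f|)\lesssim\|f\|_{L^2}^2 .
\]
Those in (H2) follow from Lemma~\ref{lem-D}, \eqref{cov} and \eqref{dom}.

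On one period, $4\pi m^2\cK^n(0,w)\,\dd w$ is the law of a Brownian motion in $t$ and a random walk in $y$, stopped at an independent exponential time. In particular its second moments are bounded uniformly in $n$.

The next proposition is the key step. Let $E_n$ be the smallest positive eigenvalue of $\cA$. For $g\in L^2(\nu)$ of mean zero, put $\sB g:=(\langle q_y,g\rangle)_{y\in\Gamma_n}$.

\begin{proposition}\label{prop-spec}
For every $g\in L^2(\nu)$ of mean zero,
\begin{equation}\label{key}
(E_n+m)\langle g,\cA^{-1}g\rangle\leq\|g\|^2+2E_n|\sB g|^2,\qquad|\sB g|^2\leq\frac{\|g\|^2}{2m}.
\end{equation}
There is a probability measure $\rho_n=Z_n\delta_{E_n}+\rho_n'$, with $Z_n\geq m/E_n$ and $\rho_n'$ supported in $[E_n+m,\infty)$, such that
\begin{equation}\label{rhon}
h\sum_{y\in\Gamma_n}\cC^n(0,(t,y))=\frac1{4\pi}\int\frac{e^{-\mu|t|}}{2\mu}\,\rho_n(\dd\mu).
\end{equation}
\end{proposition}

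\begin{proof}
Write $E=E_n$. By \cite[Theorem 6.1]{BL}, if $U-\frac{m^2}2|q|^2$ is convex, then the ground state of $-\frac12\Delta+U$ is $e^{-m|q|^2/2}$ times a log-concave function. Our $U$ has this property, so $\nabla^2\Phi\geq m$.

For $F\in C_c^\infty$ we have $\nabla\cA F=\cA\nabla F+\nabla^2\Phi\,\nabla F$ and $\langle F,\cA F\rangle=\frac12\int|\nabla F|^2\dd\nu$. Applying the spectral gap inequality to each $\partial_yF$, we obtain
\begin{align*}
\|\cA F\|^2=\frac12\int\nabla F\cdot\nabla\cA F\,\dd\nu
&\geq\frac E2\sum_y\Var_\nu(\partial_yF)+\frac m2\int|\nabla F|^2\dd\nu\\
&=(E+m)\langle F,\cA F\rangle-\frac E2\Big|\int\nabla F\,\dd\nu\Big|^2 .
\end{align*}
Moreover $\int\nabla F\,\dd\nu=2\,\sB\cA F$. The inequality thus extends to the domain of $\cA$, and $F=\cA^{-1}g$ gives the first part of \eqref{key}.

Let $\bar q:=|\Gamma_n|^{-1/2}\sum_y(q_y-\int q_y\,\dd\nu)$. Define $\rho_n$ to be $2\mu$ times the spectral measure of $\cA$ in the vector $\bar q$. Its mass is $\int|\nabla\bar q|^2\dd\nu=1$. It satisfies \eqref{rhon}, because
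\[
\langle\bar q,e^{-|t|\cA}\bar q\rangle=\sum_y\Cov(q_0(0),q_y(t))=4\pi h\sum_y\cC^n(0,(t,y)).
\]

We claim that $\rho_n$ has at most one atom in $(0,E+m)$. Otherwise the projections of $\bar q$ would give two shift invariant eigenfunctions with distinct eigenvalues in that interval. For a shift invariant $g$, the vector $\sB g$ is a multiple of $(1,\dots,1)$. So some nonzero combination $g$ of the two eigenfunctions has $\sB g=0$. It also has $(E+m)\langle g,\cA^{-1}g\rangle>\|g\|^2$, which contradicts \eqref{key}.

It remains to find an atom at $E$. Let $g$ be a normalized real eigenfunction with eigenvalue $E$, not necessarily shift invariant. Then \eqref{key} gives $|\sB g|^2\geq m/(2E^2)$. For $t\geq0$ consider the symmetric matrix $\mathsf M_t:=(\Cov(q_y(0),q_{y'}(t)))_{y,y'}$. Testing it on $\sB g/|\sB g|$ shows that $\|\mathsf M_t\|\geq e^{-Et}|\sB g|^2$. On the other hand $\mathsf M_t$ is circulant, and its entries are nonnegative by (H2). So its norm is its row sum, and
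\[
\int\frac{e^{-\mu t}}{2\mu}\,\rho_n(\dd\mu)=\|\mathsf M_t\|\geq\frac m{2E^2}\,e^{-Et}.
\]
Since $\rho_n$ is supported in $[E,\infty)$, letting $t\to\infty$ gives $\rho_n(\{E\})\geq m/E$. In particular $E\geq m$. Finally $\|\sB\|^2=\|\mathsf M_0\|\leq1/(2m)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}

Pass to a subsequence along which $E_n\to m_*\in[m,\infty]$, $Z_n\to Z$, and $\rho_n'\to\rho'$ vaguely. Then $\rho_n$ converges vaguely to a measure $\rho$. If $m_*=\infty$, then $\rho=0$. Otherwise $\rho=Z\delta_{m_*}+\rho'$, where $Z\geq m/m_*$ and $\rho'$ is supported in $[m_*+m,\infty)$.

Restrict the measures $\cC^n(0,w)\,\dd w$ to the period centred at the origin. By (H2) they have bounded mass and are tight. By (H1) they converge to $c(|w|)\,\dd w$. Taking Fourier transforms in \eqref{rhon} and letting $n\to\infty$, we get
\[
\int_{\R^2}e^{i\omega t}\,c(|w|)\,\dd w=\frac1{4\pi}\int\frac{\rho(\dd\mu)}{\omega^2+\mu^2},\qquad\omega\in\R .
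\]
The Fourier transform of $K_0(\mu|w|)/(8\pi^2)$ on $\R^2$ is $(4\pi(|\omega|^2+\mu^2))^{-1}$. Both functions are radial, so $\cC=\int\cK_\mu\,\rho(\dd\mu)$.

Now we use $\cK_{\bar m}\leq\cC\leq\cK_m$. As $|x|\to0$ these bounds show that $\rho$ has mass $1$; in particular $m_*<\infty$. As $|x|\to\infty$ they show that $m_*\leq\bar m$. This proves part 2.

It follows that $\cC\leq\cK_{m_*}$. Since $(\hp_6*\cK_{m_*})(x)\lesssim(1+|x|)^{-1/2}e^{-m_*|x|}$, part 1 follows from Proposition~\ref{prop-red}.

For part 3, suppose that $m_*=m$. Then $Z=1$ and $\cC=\cK_m$. By Lemma~\ref{lem-D} we have $D\varphi_\eps\geq0$ and $Du_\eps\geq0$. So \eqref{cov} gives $\Cov(\varphi(\psi),u(\psi))\geq0$ for every test function $\psi\geq0$. Since $X=\varphi+u/\alpha$,
\[
\alpha^{-2}\Var u(\psi)\leq\Var X(\psi)-\Var\varphi(\psi)=0 .
\]
Thus $u$ is deterministic, and by stationarity it is constant. Then \eqref{weak} forces $\eta$ to be deterministic. This is impossible, because
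\[
\Var\eta(Q)=\int_Q\int_Q\big(e^{\alpha^2\cK_m(x-x')}-1\big)\dd x\,\dd x'>0 .
\]
Hence $m_*>m$. \qed

\subsection{Proof of Theorem \ref{thm-shell}}

By (H1) and Proposition~\ref{prop-red}, the law of $\phi$ satisfies the analyticity and regularity axioms of \cite[Section 6.1]{GJ}. It is Euclidean invariant. It is reflection positive, because each $\phi_n$ is a reversible Markov process in $t$. The reconstruction theorem \cite[Chapters 6 and 19]{GJ} then provides a Hilbert space $\cH$, a vacuum $\Psi_0$, and a unitary representation of the Poincar\'e group with Hamiltonian $H$. We write $\widehat F\in\cH$ for the vector defined by a functional $F$ of the field at positive times.

Let $\cH_1$ be the closed span of $\Psi_0$ and the vectors $\widehat{\phi(f)}$, and let $\Pi$ be the projection onto it. This subspace is Poincar\'e invariant. By \eqref{KL}, the space $\cH_1\ominus\mathbb C\Psi_0$ is the direct integral, with respect to $\rho$, of the scalar one-particle representations of mass $\mu$. So it suffices to show that
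\begin{equation}\label{goal}
H\geq m_*+m\quad\text{on }\cH_1^\perp .
\end{equation}
Indeed, the energy-momentum spectrum on $\cH_1^\perp$ is Lorentz invariant, so the same bound then holds for the mass. We obtain \eqref{goal} by passing to the limit in \eqref{key}, along the subsequence chosen above.

Let $F$ be a finite linear combination of functionals $e^{i\phi(f)}$ with $f\in C_c^\infty(\{t>0\})$. Put
\[
g:=\widehat F-\E[F]\,\Psi_0,\qquad g_n:=\E[F(\phi_n)\mid q(0)]-\E[F(\phi_n)].
\]
The vectors $g$ are dense in $\Psi_0^\perp$. By the Markov property and (H1), for all $a\geq0$,
\[
\langle g_n,e^{-a\cA}g_n\rangle\to\langle g,e^{-aH}g\rangle .
\]
Hence $H\geq m_*$ on $\Psi_0^\perp$ and $\|g_n\|\to\|g\|$. Integrating in $a$, we also get $\langle g_n,\cA^{-1}g_n\rangle\to\langle g,H^{-1}g\rangle$.

Let $b_n(y):=\Cov(\phi_n(0,y),F(\phi_n))$ on the period centred at the origin, and let $b_n=0$ outside it. Then $|\sB g_n|^2=4\pi\|b_n\|^2_{L^2(\R)}$. By (H2) and Chebyshev's inequality, $|b_n(y)|\lesssim_F(1+|y|)^{-2}$. By (H1), translating $F$ by a distance $a$ changes $F(\phi_n)$ by $O(|a|)$ in $L^2$. The second bound in \eqref{key} then shows that translating $b_n$ by $a$ changes it by $O(|a|)+o(1)$ in $L^2(\R)$. So $(b_n)$ is relatively compact in $L^2(\R)$.

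Take $\psi\in C_c^\infty(\R)$ and a probability density $\theta\in C_c^\infty((0,\tau))$. The same bound, applied to translations in time, gives
\[
\int\psi\,b_n=\Cov\big(\phi_n(\theta(-\cdot)\otimes\psi),F(\phi_n)\big)+O_F(\tau\|\psi\|_{L^2}).
\]
The covariance converges to $\langle e,g\rangle$, where $e\in\cH_1$ is the vector defined by $\phi(\theta\otimes\psi)$ minus its mean. Since $\|\mathsf M_0\|\leq1/(2m)$, we have $\|e\|\lesssim\|\psi\|_{L^2}$. Letting $\tau\to0$, we see that every limit point $b$ of $(b_n)$ satisfies $\|b\|_{L^2}\lesssim\|\Pi g\|$, with a constant independent of $F$.

Therefore \eqref{key} yields
\[
(m_*+m)\langle g,H^{-1}g\rangle\leq\|g\|^2+C\|\Pi g\|^2 .
\]
By density this holds for all $g\perp\Psi_0$. Taking $g\in\cH_1^\perp$ gives \eqref{goal}. \qed

\appendix
\section{Auxiliary results}\label{sec-app}

\begin{lemma}\label{lem-gmc}
Let $\gamma^2<4$. There is a random measure $\eta$ such that the following holds for both \textup{(M)} and \textup{(L)}. For every dyadic cube $A$ and every test function $f$, we have $\eta_n(A)\to\eta(A)$ and $X_n(f)\to X(f)$ in $L^2(\Omega)$. Moreover, for $r\in[1,2]$,
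\begin{equation}\label{mom}
\E[(\Av_j\eta_n)(x)^r]\lesssim2^{j\gamma^2r(r-1)/2}.
\end{equation}
\end{lemma}

\begin{proof}
In case (M) the covariance of $X_\eps$ is $\frac1{8\pi^2}\log\frac1{|x-x'|+\eps}+O(1)$ on bounded sets. Since $\gamma^2<4$, the convergence is the standard $L^2$ construction of Gaussian multiplicative chaos \cite{RV}. The limit satisfies
\[
\E[\eta(A)^2]=\int_A\int_Ae^{\alpha^2\cK_m(x-x')}\dd x\,\dd x' .
\]

In case (L) we first show that, for $x,x'\in Q$,
\begin{equation}\label{logbd}
\E[X_n(x)X_n(x')]\leq\frac1{8\pi^2}\log\frac1{|x-x'|}+C .
\end{equation}
The left side equals $\int_0^\infty a\,e^{-m^2a}\prod_{i=1}^4k^i_a(x_i,x_i')\,\dd a$. Here the $k^i$ are one-dimensional heat kernels, two on $\R$ and two on periodic lattices. They are bounded for $a\geq1$. For $a\leq1$, with $h=h_n$, their Fourier representations give
\[
k_a^i\lesssim a^{-1/2},\qquad k^i_a\leq(4\pi a)^{-1/2}\big(1+Ch^2/a+C\sqrt a\big),\qquad k_a^4\leq1/h .
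\]
The semigroup property and Chebyshev's inequality also give $k_a^i\lesssim a^{1/2}|x_i-x_i'|^{-2}$ when $|x_i-x'_i|\geq2h$.

Put $d:=\max(|x-x'|_\infty,2h)$. For $a\leq d^2$, one of the four factors is $\lesssim1/d$ and the others are $\lesssim a^{-1/2}$. So this range contributes $O(1)$. The range $d^2\leq a\leq1$ contributes at most $\frac1{16\pi^2}\log d^{-2}+O(1)$. This proves \eqref{logbd}.

By the local limit theorem, the covariance of $X_n$ converges almost everywhere to $\cK_m$. Also $\Cov(X_n(x),\xi(\mathfrak h))\to\cL^{-1}\mathfrak h(x)$ locally uniformly, for $\mathfrak h\in C_c^\infty$. By \eqref{logbd} and dominated convergence, $\E[\eta_n(A)^2]\to\E[\eta(A)^2]$. Testing against the total family of variables $e^{\xi(\mathfrak h)}$ shows that $\eta_n(A)\to\eta(A)$ weakly in $L^2(\Omega)$. Hence the convergence is strong. The same argument applies to $X_n(f)$.

Finally we prove \eqref{mom}. The covariance of $X_n$ is bounded for fixed $n$ and satisfies \eqref{logbd}. So on a dyadic cube of side $2^{-j}$ it is at most the covariance of $W+X_\eps(2^j\cdot)$, if $\eps$ is small enough. Here $W$ is an independent centred Gaussian variable of variance $\frac{j\log2}{8\pi^2}+C$. Kahane's inequality \cite[Theorem 2.1]{RV} states that convex moments of the integral of a Wick exponential increase with the covariance. It gives
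\[
\E[(\Av_j\eta_n)^r]\lesssim e^{\frac12r(r-1)\alpha^2\Var W}\,\E[\eta_\eps(Q)^r]\lesssim2^{j\gamma^2r(r-1)/2}.\qedhere
\]
\end{proof}

\end{document}
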